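\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\WW}{\mathcal W}
\newcommand{\DD}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\title[A dimension-free Ornstein--Uhlenbeck maximal inequality]
{A dimension-free weak type $(1,1)$ bound\\ for the maximal operator of a general Ornstein--Uhlenbeck semigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
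We prove that the maximal operator of an Ornstein--Uhlenbeck semigroup in $\R^n$ is of weak type $(1,1)$ for the invariant measure, with a bound that does not depend on $n$. The covariance and the drift enter only through one number, which measures the lack of symmetry, and the dependence on this number is optimal up to a logarithm. For symmetric semigroups, and for the heat semigroup, the bound is an absolute constant. The proof uses convexity to compare a particle at rest with a system of branching particles.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to remove the dimension from the weak type $(1,1)$ inequality for Ornstein--Uhlenbeck maximal operators. We begin with the setting.

Let $Q$ and $B$ be real $n\times n$ matrices. We assume that $Q$ is symmetric and positive definite and that the spectrum of $B$ lies in the open left half-plane. The operator
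\[
\mathcal L=\tfrac12\tr(Q\nabla^2)+\langle Bx,\nabla\rangle
\]
generates the semigroup
\begin{equation}\label{kolm}
\HH_tf(x)=\int f(e^{tB}x-y)\,d\gamma_t(y),\qquad t>0,
\end{equation}
where $\gamma_t$, for $0<t\le\infty$, is the centred Gaussian measure with covariance
\[
Q_t=\int_0^te^{sB}Qe^{sB^*}\,ds .
\]
The invariant measure is $\gamma_\infty$, and the maximal operator is
\[
\HH_*f(x)=\sup_{t>0}|\HH_tf(x)|.
\]
We put
\[
\kappa=\big\|Q^{-1/2}(BQ_\infty-Q_\infty B^*)Q^{-1/2}\big\| .
\]
This number vanishes precisely when the semigroup is symmetric on $L^2(\gamma_\infty)$. In general it is the cotangent of the angle of analyticity in $L^2(\gamma_\infty)$; see \cite{CFMP}. Our main result is as follows.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $n$, $Q$ and $B$ as above and all $f\in L^1(\gamma_\infty)$,
\[
\gamma_\infty\{x\in\R^n:\HH_*f(x)>\alpha\}\le\frac{C\,(1+\kappa)\log(2+\kappa)}{\alpha}\,\|f\|_{L^1(\gamma_\infty)},\qquad\alpha>0.
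\]
\end{theorem}

In particular, all symmetric Ornstein--Uhlenbeck semigroups, in all dimensions, obey one and the same bound. Proposition \ref{sharp} shows that the factor $1+\kappa$ is necessary already in the plane. We do not know whether the logarithm is needed.

\medskip

In a fixed dimension, the weak type $(1,1)$ of $\HH_*$ is known. For the standard semigroup it is due to Muckenhoupt \cite{Mu} when $n=1$ and to Sj\"ogren \cite{Sj} for all $n$. Mauceri and Noselli \cite{MN} treated certain nonsymmetric semigroups. Casarino, Ciatti and Sj\"ogren settled first the normal case \cite{CCS1} and then the general case \cite{CCS2}, with a constant depending on $n$, $Q$ and $B$. For later work on variation, jump and oscillation bounds, see \cite{CCS3}.

For $p>1$ and symmetric semigroups, Stein's maximal theorem \cite{St} gives $L^p$ bounds independent of $n$. Whether the weak type $(1,1)$ bounds for the standard semigroup are uniform in $n$ was asked by Bogachev \cite[Section 7]{Bo}. The corresponding question for averages over Euclidean balls goes back to Stein and Str\"omberg \cite{StSt}, who obtained the bound $O(n)$. Recently Spector and Stockdale \cite{SpSt} proved the bound $O(\log n)$ for the maximal operator of the heat semigroup $H_t=e^{t\Delta/2}$, and $O(\sqrt n\log n)$ for balls. Wang, Yu, Zhang, Zhang and Zhao \cite{W} lowered both to $O(\log\log n)$. They also showed that the dimension-free problems for balls, for the heat semigroup and for the standard Ornstein--Uhlenbeck semigroup are equivalent, and they left these problems open.

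Theorem \ref{main} answers Bogachev's question, and it has the following consequences.

\begin{corollary}\label{heat}
There is an absolute constant $C$ such that, for all $n$, all $f\in L^1(\R^n)$ and all $\alpha>0$,
\[
\Big|\Big\{x\in\R^n:\sup_{t>0}|H_tf(x)|>\alpha\Big\}\Big|\le\frac C\alpha\,\|f\|_{L^1(\R^n)}.
\]
\end{corollary}

\begin{corollary}\label{infinite}
Let $\mu$ be the standard Gaussian measure on $\R^{\mathbb N}$, and let
$T_tf(x)=\int f(e^{-t}x+\sqrt{1-e^{-2t}}\,y)\,d\mu(y)$ for rational $t>0$. Then $\sup_t|T_tf|$ is of weak type $(1,1)$ with respect to $\mu$, and $T_tf\to f$ a.e.\ as $t\to0$, for every $f\in L^1(\mu)$.
\end{corollary}

According to \cite[Theorem B]{W}, the weak type $(1,1)$ quasinorm of the centred Hardy--Littlewood maximal operator over Euclidean balls in $\R^n$ is at most an absolute constant times that of $f\mapsto\sup_{1\le t\le2}H_t|f|$. Together with Corollary \ref{heat}, this gives an affirmative answer to the question of Stein and Str\"omberg.

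\begin{corollary}\label{balls}
The centred Hardy--Littlewood maximal operator over Euclidean balls in $\R^n$ is of weak type $(1,1)$, with a bound independent of $n$.
\end{corollary}

This is the only statement of the paper that depends on the preprint \cite{W}.

\medskip

Let us describe the method. If $\HH_tf$ is evaluated along a suitable random path, it becomes a martingale, as in Rota's theorem \cite{Ro}, and Doob's inequality applies. The problem is therefore to compare a particle at rest with a moving one. We do this by way of a system of branching particles indexed by dyadic time intervals. The geometric input is that $\log\HH_tf$ is convex up to a quadratic term, so that of two opposite small displacements at least one does not decrease it much. We exploit this by perturbing the drift of a conditioned Brownian motion. The idea of combining such a perturbation with semiconvexity comes from the work of Eldan and Lee \cite{EL} and Lehec \cite{Le} on Talagrand's conjecture. We also borrow the first moment count with a barrier from Bramson \cite{Br}, the change of measure along a spine from \cite{LPP}, and the use of a first hit to produce a measure of small energy from \cite{Ly,BPP}.

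\medskip

The paper is organized as follows. Section \ref{s:aux} contains three lemmata on the semigroup. In Section \ref{s:comp} we state a comparison theorem for branching particles and reduce it to an occupation time estimate. That estimate, which is the core of the paper, is proved in Section \ref{s:pert}. Section \ref{s:red} applies the comparison theorem to the level sets of $\HH_tf$. Sections \ref{s:energy} and \ref{s:end} lead from the branching system to a single moving particle and complete the proof of Theorem \ref{main}. Section \ref{s:last} deals with the sharpness and the corollaries.

\medskip

The letters $c>0$ and $C<\infty$ stand for \emph{absolute} constants, which may change from one occurrence to the next, and $a\lesssim b$ means $a\le Cb$. We write $\|A\|$ for the operator norm of a matrix, and $(\cdot,\cdot)$ and $\|\cdot\|_2$ for the scalar product and the norm in the real space $L^2(\gamma_\infty)$.

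\section{Some auxiliary results}\label{s:aux}

The substitution $x=Q^{1/2}x'$ replaces $(Q,B)$ by $(I,Q^{-1/2}BQ^{1/2})$ and leaves $\kappa$ unchanged. Until Section \ref{s:last} we therefore assume that $Q=I$, and we write
\[
\gamma=\gamma_\infty,\qquad k=1+\kappa .
\]
The matrix $R=BQ_\infty-Q_\infty B^*$ is skew-symmetric with norm $\kappa$. Since $BQ_\infty+Q_\infty B^*=-I$, we have
\begin{equation}\label{BR}
B=\tfrac12(R-I)Q_\infty^{-1},\qquad Q_\infty B^*=-\tfrac12(I+R).
\end{equation}

\begin{lemma}\label{semiconvex}
If $f\ge0$ is bounded and not a.e.\ zero, then
\[
\nabla^2\log\HH_tf\ge-\frac{3k}t\,I,\qquad t>0.
\]
\end{lemma}

\begin{proof}
By \eqref{kolm}, the function $\log\HH_tf(x)+\frac12|Q_t^{-1/2}e^{tB}x|^2$ is the logarithm of a Laplace transform, hence convex. So we must show that $\|e^{tB^*}Q_t^{-1/2}\|^2\le3k/t$. This amounts to
\begin{equation}\label{xi}
t\,|\xi(t)|^2\le3k\int_0^t|\xi(s)|^2\,ds\qquad\text{for }\xi(s)=e^{sB^*}\xi_0,\quad \xi_0\in\R^n.
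\end{equation}
Let $\zeta(s)=s\xi'(s)$. Then $\zeta'=B^*(\xi+\zeta)$, and \eqref{BR} gives
\[
\frac d{ds}\langle Q_\infty\zeta,\zeta\rangle=-|\zeta|^2-\langle(I+R)\xi,\zeta\rangle .
\]
Since $\zeta(0)=0$, an integration shows that $\|\zeta\|_{L^2(0,t)}\le k\|\xi\|_{L^2(0,t)}$. Now \eqref{xi} follows from $(s|\xi|^2)'=|\xi|^2+2\langle\xi,\zeta\rangle$.
\end{proof}

We shall also use the symmetric semigroup
\[
P_r=e^{-rS},\qquad S=\frac k2\big(-\Delta+\langle Q_\infty^{-1}x,\nabla\rangle\big).
\]
It is the transition semigroup of the diffusion
\begin{equation}\label{sde}
dX=-\frac k2\,Q_\infty^{-1}X\,dr+\sqrt k\,dW,
\end{equation}
where $W$ is a standard Brownian motion. The measure $\gamma$ is invariant, and $(S\varphi,\varphi)=\frac k2\|\nabla\varphi\|_2^2$.

\begin{lemma}\label{hyper}
The following pointwise inequalities hold.
\begin{enumerate}
\item[(i)] $|\nabla P_r\varphi|\le P_r|\nabla\varphi|$.
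\item[(ii)] $P_r\big((P_sg)^4\big)\le\big(P_{r+s}(g^2)\big)^2$ whenever $0\le r\le s/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $\nabla P_r\varphi=e^{-rkQ_\infty^{-1}/2}P_r\nabla\varphi$. For (ii), diagonalize $Q_\infty$ and start \eqref{sde} at a given point. The coordinates are then independent one-dimensional Ornstein--Uhlenbeck processes. For a coordinate with drift $-\lambda X$, the squared correlation between the positions at times $r$ and $r+s$ is
\[
\frac{e^{2\lambda r}-1}{e^{2\lambda(r+s)}-1}\le\frac r{r+s}\le\frac13 .
\]
By Nelson's hypercontractivity theorem \cite{Ne}, conditioning on $X_r$ is then a contraction from the $L^2$ functions of $X_{r+s}$ into $L^4$. This is (ii).
\end{proof}

For a family $V=(V_t)_{t>0}$ in $L^2(\gamma)$ with only finitely many nonzero members, we define the energies
\[
E_\HH(V)=\sum_t\|V_t\|_2^2+2\sum_{s<t}(\HH_{t-s}V_s,V_t),\qquad
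E_P(V)=\sum_{s,t}(P_{|t-s|}V_s,V_t).
\]

\begin{lemma}\label{sector}
One has $E_\HH(V)\le4k\,E_P(V)$.
\end{lemma}

\begin{proof}
The mean values of the $V_t$ contribute $(\sum_t\int V_t\,d\gamma)^2$ to both energies. We may thus assume that the $V_t$ have mean zero and, by density, that they are polynomials. Both semigroups preserve the polynomials of degree at most any given number. By \eqref{BR} and an integration by parts,
\begin{equation}\label{form}
(\mathcal L\varphi,\psi)=-\frac12\int\langle(I+R)\nabla\varphi,\nabla\psi\rangle\,d\gamma .
\end{equation}
Let $\varphi(r)=\sum_{t\le r}\HH_{r-t}V_t$ and $\psi(r)=\sum_{t\le r}P_{r-t}V_t$. The jumps of $\|\varphi(r)\|_2^2$ add up to $E_\HH(V)$. Between the jumps its derivative is $-\|\nabla\varphi(r)\|_2^2$, and it tends to $0$ at infinity. Arguing in the same way for $\psi$, we get
\[
E_\HH(V)=\int_0^\infty\|\nabla\varphi\|_2^2\,dr,\qquad E_P(V)=k\int_0^\infty\|\nabla\psi\|_2^2\,dr .
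\]
The difference $\eta=\varphi-\psi$ is continuous in $r$, vanishes at $0$ and solves $\eta'=\mathcal L\eta+(\mathcal L+S)\psi$. From \eqref{form},
\[
\frac d{dr}\|\eta\|_2^2\le-\|\nabla\eta\|_2^2+2\kappa\,\|\nabla\psi\|_2\,\|\nabla\eta\|_2 .
\]
Thus $\int\|\nabla\eta\|_2^2\,dr\le4\kappa^2\int\|\nabla\psi\|_2^2\,dr$, and so $E_\HH(V)\le(1+2\kappa)^2k^{-1}E_P(V)$.
\end{proof}

\section{A comparison theorem for branching particles}\label{s:comp}

\subsection{The two systems}
Fix times $0=s_0<s_1<\dots<s_{K+1}=1$ and a binary tree with generations $0,\dots,K$. A vertex of generation $l$ is said to be alive during $[s_l,s_{l+1})$. Let $\sigma(s)$, $0\le s\le1$, be a smooth family of symmetric positive definite $n\times n$ matrices with $\|\sigma(s)\|\le1$. We write points of $\R^{n+1}$ as $z=(x,y)$ with $y\in\R$, put $\ee=(0,1)$, and extend $\sigma(s)$ to $\R^{n+1}$ by $\sigma(s)\ee=\ee$. To each leaf $t$ we attach a function $\phi_t\in C^2(\R^n)$ with $\nabla^2\phi_t\ge-I$, and the set
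\[
\Omega_t=\{(x,y):\phi_t(x)+y>0\}.
\]

A \emph{state} is a triple $\omega=(s,I,z)$, where $I$ is a vertex alive at time $s$ and $z\in\R^{n+1}$. Start a particle at $\omega$ and let it move according to $dz=\sigma(s)\,dW$. At each subsequent time $s_l$, $l\le K$, every particle is replaced by two, one for each child of its vertex, and these move on independently. Let $h(\omega)$ be the probability that, for some leaf $t$, the particle labelled $t$ lies in $\Omega_t$ at time $1$. Let $p(\omega)$ be the probability of the same event when all the particles are driven by one Brownian motion, and thus stay together.

\begin{theorem}\label{comp}
One has $p\le Ch$, with an absolute constant $C$.
\end{theorem}

Clearly $0<h<1$. During the life of a vertex, $h$ solves
\begin{equation}\label{back}
\partial_sh+\tfrac12\tr(\sigma^2\nabla^2h)=0.
\end{equation}
At a branching time its left limit is $h_1+h_2-h_1h_2$, where $h_1$ and $h_2$ are the values for the two children at the same point. The assumption on $\phi_t$ is used only in the following lemma.

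\begin{lemma}\label{onetwo}
Let $U\in\R^{n+1}$, $j_-<0<j_+$ and $\mu_\pm\ge j_\pm^2|U|^2$. Then
\[
h(s,I,z)\le h(s,I,z+j_+U+\mu_+\ee)+h(s,I,z+j_-U+\mu_-\ee).
\]
\end{lemma}

\begin{proof}
The function $\Psi(x,y)=\phi_t(x)+y$ satisfies
\[
\Psi(z'+j_\pm U+\mu_\pm\ee)\ge\Psi(z')+j_\pm\langle\nabla\Psi(z'),U\rangle .
\]
So if $z'\in\Omega_t$, then at least one of the two points $z'+j_\pm U+\mu_\pm\ee$ is in $\Omega_t$. A translation of the starting point translates all the particles, and the lemma follows.
\end{proof}

\subsection{The spine}
Under $\PP_\omega$ we follow one particle $(s,I_s,z_s)$, which starts at $\omega$ and chooses a child at each branching time by tossing a fair coin. Let $g(s)$ be the number of tosses up to time $s$. The value of a function of the state along this path is indicated by a subscript, as in $h_s$. Time integrals will always begin at the starting time of the path.

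Let $b\in(0,1)$ be an absolute constant, to be chosen below. A state is called \emph{low} if $h<b$. For a low starting state $\omega$, we let
\[
\theta=\inf\{s<1:h_s\ge b\},\qquad u(\omega)=b\,\E_\omega\big[2^{g(\theta)};\ \theta<1\big],
\]
with $\theta=1$ if the set is empty. Since $h_s$ only jumps downwards, $h_\theta=b$ when $\theta<1$, and we then put $u_\theta=b$.

The number $u/b$ is the expected number of vertices during whose life $h$ reaches $b$ for the first time along their line of descent. This expectation is the same for the two systems. If the particle $t$ ends in $\Omega_t$, then a.s.\ $h$ tends to $1$ along its line. Moreover, $2^{g(s)}h_s$ is a bounded submartingale. These two observations give
\begin{equation}\label{phu}
p\le u/b\qquad\text{and}\qquad h\le u
\end{equation}
at all low states. We shall prove that $u\le2h$.

The process $2^{g(s)}u_s$, stopped at $\theta$, is a bounded martingale. Hence $u$ is a smooth solution of \eqref{back} on the low states, between the branching times, and its left limit at a branching is $u_1+u_2$. Put
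\[
v=\sigma\nabla\log u .
\]
Let $\PP^*_\omega$ be the probability measure with density $b\,2^{g(\theta)}\one_{\{\theta<1\}}/u(\omega)$ with respect to $\PP_\omega$. This is the Doob transform by $u$. Under $\PP^*_\omega$ one has $\theta<1$ a.s., the path is strong Markov up to time $\theta$, and the child $i$ is chosen with probability $u_i/(u_1+u_2)$. Further, $\widehat W=W-\int v\,ds$ is a Brownian motion up to time $\theta$, and between branchings
\begin{equation}\label{dlogu}
d\log u=\langle v,d\widehat W\rangle+\tfrac12|v|^2\,ds .
\end{equation}

\begin{proposition}\label{occ}
Assume that $u\le4h$ at all low states of generation at least $l$. Then each such state satisfies
\[
\E^*_\omega\int^\theta u_s|v_s|^2\,ds\le C_0b,
\]
where $C_0$ is an absolute constant, independent of $b$.
\end{proposition}

We postpone the proof to the next section.

\begin{proof}[Proof of Theorem \ref{comp}]
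Take $b=1/(C_0+3)$. At states that are not low, $p\le1\le h/b$. In view of \eqref{phu}, it is enough to prove $u\le2h$ at the low states. We use downward induction on the generation. In generation $K$ we have $u=h$.

Suppose that $u\le2h$ in the generations after $l$. Then $u_1+u_2\le4(h_1+h_2-h_1h_2)$ at the branching that ends generation $l$. By optional stopping, $u\le4h$ in generation $l$, so Proposition \ref{occ} applies.

Let $\omega$ be a low state of generation $l$. Under $\PP_\omega^*$, the bounded process $u_s$ has drift $u|v|^2$ by \eqref{dlogu}, and its expected jump at a branching is $-2u_1u_2/(u_1+u_2)$. It starts below $4b$ and ends at $b$. Summing over the branchings before $\theta$, we obtain
\[
2\,\E^*_\omega\sum\frac{u_1u_2}{u_1+u_2}\le C_0b+3b=1 .
\]
The bounded process $h_s/u_s$ is a $\PP^*_\omega$-martingale between the branchings. Its expected jump at a branching is $h_1h_2/(u_1+u_2)$, and it ends at $1$. Since $h_i\le u_i$,
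\[
1-\frac{h(\omega)}{u(\omega)}=\E^*_\omega\sum\frac{h_1h_2}{u_1+u_2}\le\frac12 .
\]
This completes the induction.
\end{proof}

\section{The perturbation argument}\label{s:pert}

In this section we prove Proposition \ref{occ}. All starting states are low and of generation at least $l$, so that $h\le u\le4h$ before time $\theta$. We define the \emph{depth} and the \emph{clocks}
\[
D_s=\log\frac{4b}{u_s}\ge0,\qquad\CC_A(s)=\int^s\one_{\{D_r\le A\}}|v_r|^2\,dr,\qquad s\le\theta,\quad A\ge1.
\]
The next lemma says that a path which spends a long time at depth at most $A$ has a fair chance of being stopped soon.

\begin{lemma}\label{key}
Let $A$ be larger than a suitable absolute constant, and put $N=A^6$. Let $T$ be the first time when $\CC_A=4N$, or $T=\theta$ if there is no such time. If
\begin{equation}\label{fast}
\PP^*_\omega\{\CC_{4A}(T)\le AN\}\ge\tfrac12,
\end{equation}
then
\[
\PP^*_\omega\{\CC_A(\theta)\le4AN\}\ge A^{-4}.
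\]
\end{lemma}

\begin{proof}
We drop the subscript $\omega$. On $\{T=\theta\}$ we have $\CC_A(\theta)\le4N$, so there is nothing to prove if this event has probability at least $1/4$. We may therefore assume that
\begin{equation}\label{quarter}
\PP^*\{T<\theta,\ \CC_{4A}(T)\le AN\}\ge\tfrac14 .
\end{equation}

\emph{Step 1: a family of perturbations.}
Let $\chi$ be the piecewise linear function on $[0,4N]$ that takes the values $0,1,-1,0$ at the points $0,N,3N,4N$. Thus $|\chi|\le1$ and $|\chi'|=1/N$. For integers $|j|\le2A$ we define
\[
a^j_s=\one_{\{s<T,\ D_s\le A\}}\Big(j\,\chi'(\CC_A(s))\,v_s+2j^2N^{-3/2}|v_s|\,\ee\Big)
\]
and
\[
z^j_s=z_s+\int^s\sigma a^j\,dr,\qquad\Sigma^j_s=\int^s\langle a^j,dW\rangle+\frac12\int^s|a^j|^2\,dr .
\]
For large $A$ one has $|a^j|\le3A^{-5}|v|$, so that $\int|a^j|^2\,dr\le36A^{-4}$. Also
\[
\Big|\int^s\langle a^j,v\rangle\,dr-j\chi(\CC_A(s))\Big|\le8j^2N^{-1/2}\le\frac{32}A,\qquad s\le T.
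\]
Write $dW=d\widehat W+v\,dr$, and apply Doob's inequality to $\int\langle a^j,d\widehat W\rangle$ for each $j$. We find that, outside an event of $\PP^*$-probability at most $CA^{-3}$,
\begin{equation}\label{profile}
|\Sigma^j_s-j\chi(\CC_A(s))|\le1\qquad\text{for all }s\le T\text{ and }|j|\le2A .
\end{equation}
Let $G_0$ be the event in \eqref{quarter} intersected with \eqref{profile}. Then $\PP^*(G_0)\ge1/5$.

By the Cauchy--Schwarz inequality,
\[
L:=\frac1N\int^T\one_{\{D\le A\}}|v|\,dr\le2N^{-1/2}.
\]
It follows that
\begin{equation}\label{displ}
z^j_T=z_T+jU+\mu_j\ee,\qquad\mu_j=2j^2N^{-1/2}L\ge j^2|U|^2,
\end{equation}
where the random vector $U$ does not depend on $j$ and satisfies $|U|\le L$.

\emph{Step 2: the choice of $j$.}
On $G_0$, consider
\[
\Phi(j)=\sup_{s\le T}\big(j\chi(\CC_A(s))-D_s\big).
\]
Then $\Phi(0)\le0$ and $|\Phi(j+1)-\Phi(j)|\le1$. The clock $\CC_A$ passes through the values $N$ and $3N$, and it runs only when $D\le A$. Hence $\Phi(j)\ge|j|-A$. With $\rho=2\log A$, there are consequently random integers $-2A\le j_-<0<j_+\le2A$ such that $\rho\le\Phi(j_\pm)\le\rho+1$. By \eqref{displ} and Lemma \ref{onetwo}, one of them satisfies $h(T,I_T,z_T^j)\ge h_T/2$.

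Thus we can fix a deterministic $j$ and an event $G\subset G_0$ with $\PP^*(G)\ge1/(20A)$, on which
\begin{equation}\label{G}
\rho-1\le\sup_{s\le T}(\Sigma^j_s-D_s)\le\rho+2
\qquad\text{and}\qquad h(T,I_T,z^j_T)\ge\tfrac12h_T .
\end{equation}
From now on we write $a=a^j$ and $\Sigma=\Sigma^j$. A tilde marks quantities computed along the perturbed path $(s,I_s,z^j_s)$, such as $\tilde u$, $\tilde v$, $\tilde D$, $\tilde\theta$ and $\tilde\CC_A$.

\emph{Step 3: the likelihood ratio.}
For $s\le T\wedge\tilde\theta$, let
\[
\Lambda_s=\frac{\tilde u_s}{u_s}\,e^{-\Sigma_s}=\frac{\tilde u_s}{4b}\,e^{D_s-\Sigma_s},\qquad w_s=\tilde v_s-v_s-a_s .
\]
Between branchings, It\^o's formula gives
\[
d\log\tilde u=\langle\tilde v,dW+a\,ds\rangle-\tfrac12|\tilde v|^2ds,
\]
and together with \eqref{dlogu} this yields $d\log\Lambda=\langle w,d\widehat W\rangle-\frac12|w|^2ds$. At a branching, the child $i$ is chosen with probability $u_i/(u_1+u_2)$, and $\Lambda$ is then multiplied by
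\[
\frac{\tilde u_i}{\tilde u_1+\tilde u_2}\cdot\frac{u_1+u_2}{u_i}.
\]
This factor has conditional mean $1$. Therefore
\[
\Lambda_s\qquad\text{and}\qquad\Lambda_s^{1/2}\exp\Big(\frac18\int^s|w|^2\,dr\Big),
\]
stopped at $T\wedge\tilde\theta$, are nonnegative $\PP^*$-supermartingales starting at $1$. By the maximal inequality, the following two statements hold outside an event of probability at most $CA^{-2}$.
\begin{enumerate}
\item[(a)] Neither supermartingale ever exceeds $A^2$.
\item[(b)] $\Lambda$ does not reach $1/(8e)$ after having been at most $e^{2-\rho}=e^2A^{-2}$.
\end{enumerate}
Let $G_1$ be the part of $G$ where (a) and (b) hold. Then $\PP^*(G_1)\ge1/(40A)$ for large $A$.

We claim that $\tilde\theta\le T$ on $G_1$. Suppose not. By \eqref{G}, there is an $s\le T$ with $\Sigma_s-D_s\ge\rho-2$. Since $\tilde u_s\le4b$, this gives $\Lambda_s\le e^{2-\rho}$. On the other hand, $\Sigma_T\le1$ by \eqref{profile}, because $\chi(4N)=0$. Also $\tilde u_T\ge\tilde h_T\ge h_T/2\ge u_T/8$. Thus $\Lambda_T\ge1/(8e)$, which contradicts (b).

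Since $\tilde u_{\tilde\theta}=b$, the upper bound in \eqref{G} now shows that on $G_1$
\begin{equation}\label{Lam}
\Lambda_{\tilde\theta}\ge\tfrac14e^{-\rho-2}=\frac1{4e^2A^2}.
\end{equation}
Then (a) implies $\int^{\tilde\theta}|w|^2\,dr\lesssim\log A$. For $s\le\tilde\theta$, (a) and \eqref{profile} also give
\[
D_s=\tilde D_s+\Sigma_s+\log\Lambda_s\le\tilde D_s+3A .
\]
As $\tilde v=v+a+w$, we conclude that on $G_1$
\begin{equation}\label{clock}
\tilde\CC_A(\tilde\theta)\le3\,\CC_{4A}(T)+3\int^{\tilde\theta}\big(|a|^2+|w|^2\big)\,dr\le4AN .
\end{equation}

\emph{Step 4: a change of measure.}
Let $G_2\supset G_1$ be the event that $\tilde\theta\le T$, $\tilde\theta<1$, $\tilde\CC_A(\tilde\theta)\le4AN$ and \eqref{Lam} holds. It is determined by the history up to time $\tilde\theta$. We apply Girsanov's theorem conditionally on the coin tosses, which is allowed since $\int|a|^2\,dr$ is bounded. It shows that the perturbed path has, under $e^{-\Sigma_1}\PP$, the same law as the original path has under $\PP$. Consequently,
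\begin{align*}
\PP^*\{\CC_A(\theta)\le4AN\}
&=\frac b{u(\omega)}\,\E\big[e^{-\Sigma_1}2^{g(\tilde\theta)};\ \tilde\theta<1,\ \tilde\CC_A(\tilde\theta)\le4AN\big]\\
&\ge\frac b{u(\omega)}\,\E\big[e^{-\Sigma_{\tilde\theta}}2^{g(\tilde\theta)};\ G_2\big]
=\E^*\big[\Lambda_{\tilde\theta};\ G_2\big]\ge cA^{-3}.
\end{align*}
This exceeds $A^{-4}$ for large $A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{occ}]
Let $\Theta(A)=\sup_\omega\E^*_\omega\,\CC_A(\theta)$. We first need a crude bound. The process $\log u$ stays below $\log4b$, and its expected decrease at a branching is at most $\log2$. So \eqref{dlogu} and a localization show that $\E^*_\omega\int^\theta|v|^2\,ds\le2(D(\omega)+K)$. The clock $\CC_A$ does not start until $D\le A$, and the strong Markov property gives
\begin{equation}\label{crude}
\Theta(A)\le2(A+K).
\end{equation}

Let $A$ and $N$ be as in Lemma \ref{key}. For $i\ge0$, let $\tau_i$ be the first time when $\CC_A=4Ni$. We call an index $i$ with $\tau_i<\theta$ \emph{fast} if the state at time $\tau_i$ satisfies \eqref{fast}, and \emph{slow} otherwise.

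If $i$ is slow, the conditional expectation of the increase of $\CC_{4A}$ between $\tau_i$ and $\tau_{i+1}\wedge\theta$ is at least $AN/2$. The expected number of slow indices is therefore at most $2\Theta(4A)/(AN)$.

If $i$ is fast, Lemma \ref{key} shows that $\CC_A(\theta)-4Ni\le4AN$ with conditional probability at least $A^{-4}$. On any path, this inequality holds for at most $A+1$ indices with $\tau_i<\theta$. The expected number of fast indices is therefore at most $A^4(A+1)$.

Each index accounts for at most $4N$ units of $\CC_A$, and so
\[
\Theta(A)\le\frac8A\,\Theta(4A)+8A^{11}.
\]
For $A$ larger than an absolute constant, $F(A)=A^{-11}\Theta(A)$ thus satisfies $F(A)\le8+\frac12F(4A)$. By \eqref{crude}, $F(4^iA)\to0$ as $i\to\infty$, and iteration gives $F(A)\le16$. Since $\Theta$ is increasing, $\Theta(A)\lesssim A^{11}$ for all $A\ge1$. Finally,
\[
\E^*_\omega\int^\theta u|v|^2\,ds\le4b\sum_{A=1}^\infty e^{1-A}\,\Theta(A)\lesssim b .\qedhere
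\]
\end{proof}

\section{Reduction to a branching system}\label{s:red}

Let $f\ge0$ be bounded and not a.e.\ zero. By a dyadic interval we mean an interval $(i2^m,(i+1)2^m]$ with integers $i\ge0$ and $m$. The left and right halves of a dyadic interval $I$ are denoted by $I_1$ and $I_2$, and its parent by $\hat I$. We write $\DD_j(I)$ for the set of its dyadic subintervals of length $2^{-j}|I|$.

Fix positive integers $M$ and $K$. Let $\mathcal T$ be the tree of the dyadic subintervals of $I_0=(0,2^M]$ of length at least $2^{M-K}$. We identify each leaf with its right endpoint $t$.

We attach random points $X_I\in\R^n$ to the vertices. The point $X_{I_0}$ has law $\gamma$. For $J\ne I_0$, we obtain $X_J$ by running the diffusion \eqref{sde} from $X_{\hat J}$ during a time $\delta_J=|J|/8$, using independent Brownian motions for different $J$. Each $X_I$ then has law $\gamma$. The total time from $I$ to a leaf is
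\[
r_I=\big(|I|-2^{M-K}\big)/8 .
\]
Thus $r_I\le|I|/8$, and $r_I\ge|I|/16$ unless $I$ is a leaf. Define
\begin{align*}
h_I(x)&=\PP\{\HH_tf(X_t)>1\text{ for some leaf }t\in I\mid X_I=x\},\\
E_I&=\{x:\HH_tf(x)>e\text{ for some leaf }t\in I\},\qquad p_I=P_{r_I}\one_{E_I}.
\end{align*}
With $\bar h_J=P_{\delta_J}h_J$ and $\bar p_J=P_{\delta_J}p_J$, we have
\begin{equation}\label{rec}
h_I=\bar h_{I_1}+(1-\bar h_{I_1})\,\bar h_{I_2},\qquad p_I\le\bar p_{I_1}+\bar p_{I_2}.
\end{equation}
At the leaves, $p_t\le h_t$. Finally, we put
\[
\mm=\int h_{I_0}\,d\gamma .
\]

\begin{lemma}\label{local}
Let $I\in\mathcal T$ have left endpoint $a>0$, and let $\rho_I=k^2|I|/a$. Then $p_I\lesssim h_I+\rho_I$.
\end{lemma}

\begin{proof}
We may assume that $I$ is not a leaf. Let $J$ be a child of $I$, and consider the particles in the subtree of $J$, given $X_I=x$. If $X(r)$, $0\le r\le r_I$, is the path of one of them, we put
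\[
\zeta_s=(kr_I)^{-1/2}\sigma(s)X(sr_I),\qquad\sigma(s)=e^{-(1-s)kr_IQ_\infty^{-1}/2},\qquad0\le s\le1.
\]
By \eqref{sde}, $d\zeta=\sigma(s)\,dW$ for a standard Brownian motion $W$. The functions
\[
\phi_t(\zeta)=\rho_I^{-1}\big(\log\HH_tf(\sqrt{kr_I}\,\zeta)-1\big),\qquad t\in J,
\]
satisfy $\nabla^2\phi_t\ge-I$, by Lemma \ref{semiconvex}. We add the coordinate $y$, starting at $0$, and apply Theorem \ref{comp}.

When the particles stay together, the final value of $y$ is positive with probability $1/2$, independently of $\zeta$. So $p\ge\bar p_J(x)/2$. In the branching system, let $Y_t$ be the final $y$ coordinate of the particle $t$. If $\phi_t+Y_t>0$, then $\HH_tf(X_t)>1$ or $Y_t>1/\rho_I$. The vertices $l$ generations below $J$ contribute $2^l$ Gaussian increments to the $Y_t$, each of variance at most $2^{-l}$. Hence
\[
\E\max_t|Y_t|\lesssim\sum_{l\ge0}\sqrt{(l+1)2^{-l}}\lesssim1,
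\]
and so $h\le\bar h_J(x)+C\rho_I$. It follows that $\bar p_J\lesssim\bar h_J+\rho_I$. Summing over the two children and using \eqref{rec}, we obtain the lemma.
\end{proof}

\begin{proposition}\label{static}
One has $\gamma(E_{I_0})\lesssim\log(2+\kappa)\,\mm$.
\end{proposition}

\begin{proof}
Write $L=\log(2+\kappa)$. We first consider intervals whose left endpoint is positive. For these $\rho_I\le k^2$, and $\rho_J\le\rho_I/2$ if $J$ is a child of $I$. So along any decreasing chain of such intervals, the sum of $\min(1,\rho_I)$ is at most $C_1L$. Put
\[
\varepsilon_I=\frac{\min(1,\rho_I)}{2C_1L},
\]
and let $\eta_I\le1/2$ be the largest sum of the $\varepsilon$'s along a chain starting at $I$. We claim that
\[
p_I\le\frac{C_2L}{1-\eta_I}\,h_I
\]
for an absolute constant $C_2$, which we take so large that $C_2L\ge1$.

The claim is clear at the leaves. At points where $h_I\ge\varepsilon_I$, it follows from Lemma \ref{local} and $p_I\le1$. At points where $h_I<\varepsilon_I$, \eqref{rec} gives $\bar h_{I_1}+\bar h_{I_2}\le h_I/(1-\varepsilon_I)$. The claim then follows from the one for the children $J$, since $(1-\varepsilon_I)(1-\eta_J)\ge1-\eta_I$. Thus $p_I\le2C_2L\,h_I$.

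For intervals with left endpoint $0$, we prove by induction that $p_I\le4C_2L\,h_I$. This is clear at the leaf and at points where $h_I\ge1/2$. At other points $\bar h_{I_1}<1/2$, and \eqref{rec} gives
\[
p_I\le4C_2L\,\bar h_{I_1}+2C_2L\,\bar h_{I_2}\le4C_2L\,h_I .
\]
Now take $I=I_0$ and integrate with respect to $\gamma$.
\end{proof}

\section{The energy of the first hit}\label{s:energy}

It remains to estimate $\mm$. For this we study the leftmost leaf $t$ for which $\HH_tf(X_t)>1$. Let $\mathcal F_I$ be the $\sigma$-field generated by the points attached to $I$ and its ancestors. Define
\[
\pi_{I_0}=1,\qquad\pi_{I_1}=\pi_I,\qquad\pi_{I_2}=\pi_I\big(1-\bar h_{I_1}(X_I)\big),
\]
and
\[
Z_I=\pi_I\,h_I(X_I),\qquad Z_J^-=\pi_J\,\bar h_J(X_{\hat J}),\qquad\Delta_J=Z_J-Z_J^- .
\]
Then $0\le Z_I\le1$ and $\E Z_{I_0}=\mm$. By \eqref{rec},
\begin{equation}\label{flow}
\E[Z_J\mid\mathcal F_{\hat J}]=Z_J^-,\qquad Z_I=Z_{I_1}^-+Z_{I_2}^- .
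\end{equation}
We also need the functions
\[
\bar Z_I(x)=\E[Z_I\mid X_I=x],\qquad\bar Z^-_J(x)=\E[Z_J^-\mid X_{\hat J}=x].
\]
For a leaf $t$ we write $V_t=\bar Z_t$, and we let $V_t=0$ for all other $t>0$. Then
\begin{equation}\label{V}
0\le V_t\le\one_{\{\HH_tf>1\}},\qquad\sum_t\int V_t\,d\gamma=\mm .
\end{equation}

\begin{lemma}\label{sums}
Let $\Gamma_I=\E[Z^-_{I_1}Z^-_{I_2}]$ for $I$ not a leaf, and $q_J=\|\bar Z_J\|_2^2-\|P_{\delta_J}\bar Z_J\|_2^2$ for $J\ne I_0$. Then
\[
\sum_I\Gamma_I\le\mm,\qquad\sum_J\E\Delta_J^2\le3\mm,\qquad\sum_Jq_J\le14\mm .
\]
\end{lemma}

\begin{proof}
By \eqref{flow}, $Z^-_{I_2}=\sum_{t\in I_2}\E[Z_t\mid\mathcal F_I]$. Further, $Z^-_{I_1}=\pi_I-\pi_{I_2}$. Hence
\[
\sum_I\Gamma_I=\sum_t\E\Big[Z_t\sum_{I:\,t\in I_2}(\pi_I-\pi_{I_2})\Big]=\sum_t\E[Z_t(1-\pi_t)]\le\mm .
\]
Since $\E\Delta_J^2=\E Z_J^2-\E(Z_J^-)^2$, it follows from \eqref{flow} that
\[
\sum_J\E\Delta_J^2=\sum_t\E Z_t^2-\E Z_{I_0}^2+2\sum_I\Gamma_I\le3\mm .
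\]

For the last estimate, let $\varphi=\bar Z_J$. The variable $\varphi(X_J)-P_{\delta_J}\varphi(X_{\hat J})$ has conditional mean zero given $\mathcal F_{\hat J}$, and its second moment is $q_J$. Therefore
\begin{align*}
\|\varphi\|_2^2=\E[Z_J\,\varphi(X_J)]
&\le(\bar Z_J^-,P_{\delta_J}\varphi)+\big(q_J\,\E\Delta_J^2\big)^{1/2}\\
&\le\tfrac12\|\bar Z_J^-\|_2^2+\tfrac12\big(\|\varphi\|_2^2-q_J\big)+\tfrac14q_J+\E\Delta_J^2 .
\end{align*}
In other words, $\|\bar Z_J\|_2^2+\frac12q_J\le\|\bar Z_J^-\|_2^2+2\,\E\Delta_J^2$. The functions $\bar Z^-_{I_1}$ and $\bar Z^-_{I_2}$ are nonnegative with sum $\bar Z_I$, so their squared norms add up to at most $\|\bar Z_I\|_2^2$. Summation over $J$ gives $\frac12\sum_Jq_J\le\|\bar Z_{I_0}\|_2^2+6\mm\le7\mm$.
\end{proof}

For $s\ne t$, let $d(s,t)$ be the length of the smallest dyadic interval containing $s$ and $t$, and let $d(t,t)=0$. For $\lambda\ge1$ we define the dyadic energy
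\[
\WW_\lambda=\sum_{s,t}(P_{\lambda d(s,t)}V_s,V_t).
\]
We also write $V_I=\sum_{t\in I}V_t$ and $\beta(x)=e^{-x}-e^{-2x}$.

\begin{proposition}\label{dyadic}
One has $\WW_1\lesssim\mm$.
\end{proposition}

\begin{proof}
Let $G_{I_0}=P_{|I_0|/2}$, and let $G_I=\beta(|I|S)^{1/2}$ for the other $I\in\mathcal T$. A telescoping sum shows that
\[
\WW_1=\sum_{I\in\mathcal T}\|G_IV_I\|_2^2+\sum_t\big(V_t-P_{2^{M-K}}V_t,\,V_t\big).
\]
The last sum is at most $\mm$, by \eqref{V}.

Fix $I\in\mathcal T$ and a polynomial $\psi_0$ with $\|\psi_0\|_2=1$, and let $\varphi=G_I\psi_0$. The operator $G_I$ is $P_{|I|/2}$ times a contraction. By the spectral theorem, we can thus write
\begin{equation}\label{psi}
\varphi=P_{|I|/4}\psi,\qquad k|I|\,\|\nabla\psi\|_2^2=2|I|\,(S\psi,\psi)\lesssim1 .
\end{equation}
For $J\in\mathcal T$ with $J\subsetneq I$, consider the martingale difference
\[
d_J=P_{r_J}\varphi(X_J)-P_{r_{\hat J}}\varphi(X_{\hat J}).
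\]
Repeated use of \eqref{flow} gives
\begin{equation}\label{pair}
(G_IV_I,\psi_0)=\sum_{t\in I}\E[Z_t\,\varphi(X_t)]=(P_{r_I}\varphi,\bar Z_I)+\sum_{J\subsetneq I}\E[\Delta_Jd_J].
\end{equation}

By It\^o's formula, $d_J$ is the stochastic integral of $\sqrt k\,\nabla P_r\varphi$ over a time interval of length $\delta_J$, where $r$ is the time remaining to the leaves. We apply the Burkholder--Davis--Gundy inequality and then both parts of Lemma \ref{hyper}, recalling that $r_I\le|I|/8$. This gives
\[
\E[d_J^4\mid X_I]\lesssim k^2\delta_J^2\,P_{r_I}\big(|\nabla\varphi|^4\big)(X_I)\le k^2\delta_J^2\,\Big(P_{r_I+|I|/4}\big(|\nabla\psi|^2\big)(X_I)\Big)^2 .
\]
There are $2^j$ intervals in $\DD_j(I)$, so \eqref{psi} implies
\[
\E\max_{J\in\DD_j(I)}d_J^2\le\E\Big(\sum_{J\in\DD_j(I)}\E[d_J^4\mid X_I]\Big)^{1/2}\lesssim2^{-j/2}.
\]
Let $Y_{I,j}=\sum_{J\in\DD_j(I)\cap\mathcal T}|\Delta_J|$. Taking the supremum over $\psi_0$ in \eqref{pair}, we get
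\begin{equation}\label{GV}
\|G_IV_I\|_2\le\|G_I\bar Z_I\|_2+C\sum_{j\ge1}2^{-j/4}\big(\E Y_{I,j}^2\big)^{1/2}.
\end{equation}

Since $\beta(x)\le4(1-e^{-x/4})$, we have $\|G_I\bar Z_I\|_2^2\le4q_I$ for $I\ne I_0$. For $I=I_0$ this square is at most $\mm$.

To estimate $Y_{I,j}$, consider two distinct intervals $J,J'\in\DD_j(I)$ with last common ancestor $I'$. Then $\Delta_J$ and $\Delta_{J'}$ are independent given $\mathcal F_{I'}$. By \eqref{flow}, the sum of $|\Delta_J|$ over those $J$ that lie in the half $I'_i$ has conditional expectation at most $2Z^-_{I'_i}$. So the pairs with last common ancestor $I'$ contribute at most $8\Gamma_{I'}$ to $\E Y_{I,j}^2$. For fixed $j$, each $I'$ arises from at most $j$ intervals $I$, and Lemma \ref{sums} yields
\[
\sum_I\E Y_{I,j}^2\le(3+8j)\,\mm .
\]
The proposition follows if we take the $\ell^2$ norm over $I$ in \eqref{GV}.
\end{proof}

\section{From the tree to the half-line}\label{s:end}

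In this section we replace the dyadic distance by the Euclidean one and finish the proof of Theorem \ref{main}. Sums over $I$ now run over all dyadic intervals.

\begin{lemma}\label{scalar}
Let $(c_t)_{t>0}$ be real numbers, only finitely many of them nonzero. For $I=(a,a']$, put
\[
c(I)=\sum_{t\in I}c_t,\qquad m(I)=\sum_{t\in I}\frac{a'-t}{|I|}\,c_t .
\]
Then for every $\lambda>0$
\[
\sum_{s,t}e^{-\lambda|s-t|}c_sc_t\lesssim\sum_I\beta(\lambda|I|)\big(c(I)^2+m(I)^2\big).
\]
\end{lemma}

\begin{proof}
The left-hand side is the value at the measure $\nu=\sum c_t\delta_t$ of the positive quadratic form
\[
\nu\longmapsto\frac1\pi\int\frac\lambda{\lambda^2+\xi^2}\,|\hat\nu(\xi)|^2\,d\xi .
\]
Consider the dyadic intervals $I=(a,a']$ for which $1/2<\lambda|I|\le1$. On each $[a,a')$ define $F(r)=\sum_{a<t\le r}c_t$, and let $F=0$ for $r<0$. Then
\[
\nu=F'+\sum_Ic(I)\,\delta_{a'},
\]
the sum being taken over these intervals. At $F'$ the form is at most $2\lambda\int F^2$, by Plancherel's theorem. At the second term it is at most $C\sum_Ic(I)^2$, by Schur's test.

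The mean of $F$ over $I$ is $m(I)$. For a dyadic $J\subset I$, the means over the two halves of $J$ differ by $c(J_1)+m(J_2)-m(J_1)$. The Haar expansion of $F$ on $I$ thus shows that
\[
\int_IF^2\lesssim\sum_{J\subset I}|J|\big(c(J)^2+m(J)^2\big).
\]
It remains to observe that $x\lesssim\beta(x)$ for $0<x\le1$.
\end{proof}

\begin{proposition}\label{euclid}
One has $E_P(V)\lesssim\WW_1$.
\end{proposition}

\begin{proof}
By telescoping,
\begin{equation}\label{Wl}
\WW_\lambda=\mm^2+\sum_I\big\|\beta(\lambda|I|S)^{1/2}V_I\big\|_2^2 .
\end{equation}
Since $\beta(\lambda x)\le\lambda\beta(x)$ for $\lambda\ge1$, it follows that $\WW_\lambda\le\lambda\WW_1$.

Let $V_{I,j}$ be the sum of the $V_J$ over those $J\in\DD_j(I)$ which are left halves of their parents. For $I=(a,a']$, the binary expansion of $(a'-t)/|I|$ shows that
\[
\sum_{t\in I}\frac{a'-t}{|I|}\,V_t=\sum_{j\ge1}2^{-j}V_{I,j}.
\]
We expand the $V_t$ in an orthonormal basis of eigenfunctions of $S$ and apply Lemma \ref{scalar} to each coefficient. The constant eigenfunction contributes $\mm^2$. In view of \eqref{Wl} and Minkowski's inequality, we obtain
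\begin{equation}\label{EP}
E_P(V)^{1/2}\lesssim\WW_1^{1/2}+\sum_{j\ge1}2^{-j}\Big(\sum_I\big((P_{|I|}-P_{2|I|})V_{I,j},V_{I,j}\big)\Big)^{1/2}.
\end{equation}

Fix $j$, and expand each scalar product here as a sum over pairs $J,J'\in\DD_j(I)$. By \eqref{Wl}, the terms with $J=J'$, summed over $I$, give at most $\WW_{2^j}\le2^j\WW_1$. Since the $V_t$ are nonnegative, a term with $J\ne J'$ is at most $(P_{|I|}V_J,V_{J'})$. If $s\in J$ and $t\in J'$, then $|I|=2^id(s,t)$ for some $0\le i<j$. These terms therefore give at most
\[
\sum_{i=0}^{j-1}\WW_{2^i}\le2^j\WW_1 .
\]
So the $j$th term in \eqref{EP} is at most $C2^{-j/2}\WW_1^{1/2}$, and we can sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We keep the notation of Section \ref{s:red}. Let $(\xi_r)_{r\ge0}$ be the stationary Markov process with transition semigroup $(\HH_r)$ and law $\gamma$, and put $Y_t=\xi_{2^M-t}$. Then
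\[
\HH_tf(Y_t)=\E\big[f(\xi_{2^M})\mid\xi_r,\ r\le2^M-t\big]
\]
is a martingale as $t$ decreases. The random variable $\mathcal N=\sum_tV_t(Y_t)$ has $\E\mathcal N=\mm$ and $\E\mathcal N^2=E_\HH(V)$. By \eqref{V} and Doob's inequality,
\[
\PP\{\mathcal N>0\}\le\PP\Big\{\max_t\HH_tf(Y_t)>1\Big\}\le\|f\|_{L^1(\gamma)} .
\]
Lemma \ref{sector} and Propositions \ref{euclid} and \ref{dyadic} show that $E_\HH(V)\lesssim k\,\mm$. So the Cauchy--Schwarz inequality gives
\[
\mm^2\le\PP\{\mathcal N>0\}\,\E\mathcal N^2\lesssim k\,\mm\,\|f\|_{L^1(\gamma)} .
\]
Together with Proposition \ref{static}, this yields
\[
\gamma(E_{I_0})\lesssim k\log(2+\kappa)\,\|f\|_{L^1(\gamma)} .
\]
Now let first $K$ and then $M$ tend to infinity. Since $\HH_tf(x)$ is continuous in $t>0$, we obtain the same bound for $\gamma\{\HH_*f>e\}$. The general case follows by homogeneity, the inequality $\HH_*f\le\HH_*|f|$ and monotone convergence.
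\end{proof}

\section{Sharpness and consequences}\label{s:last}

\begin{proposition}\label{sharp}
For every $\kappa\ge0$ there is an Ornstein--Uhlenbeck semigroup in $\R^2$ with this value of $\kappa$, for which the weak type $(1,1)$ quasinorm of $\HH_*$ is at least $c(1+\kappa)$.
\end{proposition}

\begin{proof}
Let $J$ be the rotation through a right angle, and take $Q=2I$ and $B=-I+\kappa J$. Then $Q_\infty=I$, and the parameter of the semigroup is indeed $\kappa$. Constant functions show that the quasinorm is at least $1$, so we may assume that $\kappa$ is large.

Take $x_0$ with $|x_0|^2=\kappa$. When the probability measures $f\,d\gamma_\infty$ concentrate at $x_0$, the functions $\HH_tf(x)$ converge to
\[
\frac{e^{\kappa/2}}{1-e^{-2t}}\,\exp\Big(-\frac{|x_0-e^{tB}x|^2}{2(1-e^{-2t})}\Big).
\]
Suppose that $\kappa^{1/2}\le|x|\le\kappa^{1/2}+\kappa^{-1/2}$. We can choose $t\in[2\pi/\kappa,4\pi/\kappa]$ so that $e^{tB}x$ is a positive multiple of $x_0$. Then $|x_0-e^{tB}x|\lesssim\kappa^{-1/2}$, and the limit above is at least $c\kappa e^{\kappa/2}$. The annulus in question has $\gamma_\infty$ measure at least $ce^{-\kappa/2}$, and Fatou's lemma completes the proof.
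\end{proof}

\begin{proof}[Proof of Corollary \ref{heat}]
It is enough to consider bounded $f\ge0$ with compact support. Let $\HH^\varepsilon_t$ be the semigroup with $Q=I$ and $B=-\varepsilon I$. It has $\kappa=0$, and its invariant measure is a multiple of $e^{-\varepsilon|x|^2}dx$. Theorem \ref{main} gives
\[
\int_{\{\HH^\varepsilon_*f>\alpha\}}e^{-\varepsilon|x|^2}\,dx\le\frac C\alpha\int f\,dx .
\]
For each $t$ and $x$ one has $\HH^\varepsilon_tf(x)\to H_tf(x)$ as $\varepsilon\to0$, and we conclude by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{infinite}]
On functions of finitely many coordinates, $T_t$ is the semigroup with $Q=2I$ and $B=-I$, so Theorem \ref{main} applies with $\kappa=0$. Such functions are dense in $L^1(\mu)$, and each $T_t$ is a contraction of $L^1(\mu)$. The weak type inequality therefore extends to all of $L^1(\mu)$, first for finite sets of times and then for all rational times. The a.e.\ convergence follows in the usual way, since it holds for bounded continuous functions of finitely many coordinates.
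\end{proof}

\begin{thebibliography}{99}

\bibitem{BPP} I. Benjamini, R. Pemantle and Y. Peres, Martin capacity for Markov chains, \emph{Ann. Probab.} \textbf{23} (1995), 1332--1346.

\bibitem{Bo} V. I. Bogachev, Ornstein--Uhlenbeck operators and semigroups, \emph{Russian Math. Surveys} \textbf{73} (2018), 191--260.

\bibitem{Br} M. Bramson, Maximal displacement of branching Brownian motion, \emph{Comm. Pure Appl. Math.} \textbf{31} (1978), 531--581.

\bibitem{CCS1} V. Casarino, P. Ciatti and P. Sj\"ogren, The maximal operator of a normal Ornstein--Uhlenbeck semigroup is of weak type $(1,1)$, arXiv:1705.00833.

\bibitem{CCS2} V. Casarino, P. Ciatti and P. Sj\"ogren, On the maximal operator of a general Ornstein--Uhlenbeck semigroup, \emph{Math. Z.} \textbf{301} (2022), 2393--2413; arXiv:1901.04823.

\bibitem{CCS3} V. Casarino, P. Ciatti and P. Sj\"ogren, Sharp variational, jump and oscillation bounds in a general Gaussian context, arXiv:2609.19959.

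\bibitem{CFMP} R. Chill, E. Fa\v sangov\'a, G. Metafune and D. Pallara, The sector of analyticity of the Ornstein--Uhlenbeck semigroup on $L^p$ spaces with respect to invariant measure, \emph{J. London Math. Soc.} \textbf{71} (2005), 703--722.

\bibitem{EL} R. Eldan and J. R. Lee, Regularization under diffusion and anticoncentration of the information content, \emph{Duke Math. J.} \textbf{167} (2018), 969--993.

\bibitem{Le} J. Lehec, Regularization in $L_1$ for the Ornstein--Uhlenbeck semigroup, \emph{Ann. Fac. Sci. Toulouse Math.} \textbf{25} (2016), 191--204.

\bibitem{Ly} R. Lyons, Random walks, capacity and percolation on trees, \emph{Ann. Probab.} \textbf{20} (1992), 2043--2088.

\bibitem{LPP} R. Lyons, R. Pemantle and Y. Peres, Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes, \emph{Ann. Probab.} \textbf{23} (1995), 1125--1138.

\bibitem{MN} G. Mauceri and L. Noselli, The maximal operator associated to a non-symmetric Ornstein--Uhlenbeck semigroup, \emph{J. Fourier Anal. Appl.} \textbf{15} (2009), 179--200.

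\bibitem{Mu} B. Muckenhoupt, Poisson integrals for Hermite and Laguerre expansions, \emph{Trans. Amer. Math. Soc.} \textbf{139} (1969), 231--242.

\bibitem{Ne} E. Nelson, The free Markoff field, \emph{J. Funct. Anal.} \textbf{12} (1973), 211--227.

\bibitem{Ro} G.-C. Rota, An ``Alternierende Verfahren'' for general positive operators, \emph{Bull. Amer. Math. Soc.} \textbf{68} (1962), 95--102.

\bibitem{Sj} P. Sj\"ogren, On the maximal function for the Mehler kernel, in \emph{Harmonic Analysis (Cortona, 1982)}, Lecture Notes in Math. 992, Springer, 1983, 73--82.

\bibitem{SpSt} D. Spector and C. B. Stockdale, The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$, arXiv:2609.05377.

\bibitem{St} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Ann. of Math. Stud. 63, Princeton Univ. Press, 1970.

\bibitem{StSt} E. M. Stein and J.-O. Str\"omberg, Behavior of maximal functions in $\R^n$ for large $n$, \emph{Ark. Mat.} \textbf{21} (1983), 259--269.

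\bibitem{W} Z. Wang, J. Yu, F. Zhang, X. Zhang and S. Zhao, The Lebesgue differentiation theorem in infinite dimensions, arXiv:2612.15441.

\end{thebibliography}

\end{document}
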